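\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\n}{\nabla}
\newcommand{\ov}{\overline}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cyl}{\mathbf{c}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defses}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Partial regularity for curvature flows]{Partial regularity for Alexandrov immersed fully nonlinear curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed Alexandrov immersed hypersurfaces of $\R^{n+1}$ moving by an arbitrary concave, uniformly parabolic, one-homogeneous function of the principal curvatures. We show that noncollapsing yields a monotonicity formula and an $\e$-regularity theorem for these flows. It follows that the singular set at the first singular time has finite $(n-1)$-dimensional measure, with a smaller dimension when the curvature cone excludes some cylinders. We also obtain integral curvature bounds at the critical exponent, and a bound on the intrinsic diameter for surfaces and for two-convex hypersurfaces.
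\end{abstract}
\maketitle

\section{Introduction}

A central result on mean convex Mean Curvature Flow (MCF) in $\R^{n+1}$ is White's theorem \cite{White} that the singular set has dimension at most $n-1$. Colding and Minicozzi \cite{CM} proved that its $(n-1)$-dimensional measure is finite. Integral curvature bounds below the critical exponent are due to Head \cite{Head} and Cheeger--Haslhofer--Naber \cite{CHN}. The critical bound, and with it a bound on the intrinsic diameter, was obtained by Gianniotis and Haslhofer \cite{GH} for two-convex flows and by Huang and Jiang \cite{HJ} for embedded surfaces. The results on the singular set and on the critical exponent rest on Huisken's monotonicity formula \cite{Huisken90}.

Noncollapsing is available for many more flows. Andrews' two-point argument \cite{AndrewsNC} was extended to all concave speeds by Andrews--Langford--McCoy \cite{ALM}, and to Alexandrov immersed MCF by Lambert and M\"ader-Baumdicker \cite{LM}. Concave flows are needed, for instance, in Brendle and Huisken's surgery for two-convex hypersurfaces of Riemannian manifolds \cite{BH}. Several pinching estimates are known for them \cite{BrendleHung,LL,Lynch}. However, Huisken's formula does not apply, and we know of no estimate on the size of the singular set for a general concave speed.

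In this paper we show that noncollapsing can take the place of Huisken's formula. We work in the following class, which contains all closed embedded hypersurfaces.

\begin{defses}
An immersion $X_0:M^n\to\R^{n+1}$ with unit normal $\nu$ is \emph{Alexandrov immersed} if it extends to an immersion $G:\ov\Omega\to\R^{n+1}$ of a compact manifold with $\partial\ov\Omega=M^n$, in such a way that $\nu$ points outwards.
\end{defses}

Let such a hypersurface move with a concave, uniformly parabolic speed $F$, as specified in Section \ref{sec:notation}. Let $m\geq1$ be the least integer for which the curvatures of $S^m\times\R^{n-m}$ lie in the closed curvature cone of the flow. Our main result is:
\begin{center}
\emph{The singular set at the first singular time has finite $(n-m)$-dimensional upper Minkowski content, and hence finite $(n-m)$-dimensional Hausdorff measure.}
\end{center}
This is Theorem \ref{thm:singular}. It combines an $\e$-regularity theorem (Theorem \ref{thm:epsreg}) with the following:
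\begin{center}
\emph{There is a bounded function $w$ such that $\int_{M_t}F^me^{-Kw}d\mu$ is non-increasing for large $K$. In particular $\int_{M_t}|A|^md\mu$ stays bounded.}
\end{center}
See Theorems \ref{thm:w} and \ref{thm:mono}. In Theorems \ref{thm:diam} and \ref{thm:cyl} we then deduce:
\begin{center}
\emph{The intrinsic diameter stays bounded if $n=2$ or the flow is uniformly two-convex. In all dimensions, every singular point has a blow-up sequence converging locally to a shrinking sphere or cylinder.}
\end{center}

No convexity estimate, gradient estimate or classification of ancient solutions is used. If $m\geq2$, the bounds on the singular set, the curvature and the diameter hold for all immersions. For example, consider any closed immersed hypersurface with $\sigma_1,\dots,\sigma_k>0$, $k\geq2$, moving with speed $\sigma_k^{1/k}$ or $\sigma_k/\sigma_{k-1}$. Its singular set has finite $(n-k)$-dimensional measure. The new content lies in nonlinear speeds. We treat only the first singular time, and do not construct a flow beyond it.

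The argument starts from a negative gradient term in the evolution of the inscribed curvature. This term was exploited by Brendle \cite{Brendle} for MCF and appears for nonlinear speeds in \cite{AL,BrendleHung,LL}. We observe that it controls exactly the part of $\n A$ which the evolution of $|A|/F$ misses. The linearised flow with source $|\n A|^2/F$ therefore has a solution $Fw$ with $w$ bounded. The weight $e^{-Kw}$ then absorbs every error which is quadratic in $\n A$, including the error made by putting the linearised operator in divergence form.

\section{Notation}\label{sec:notation}

Let $n\geq2$ and let $\Gamma\subset\R^n$ be an open, convex, symmetric cone. Let $f:\Gamma\to(0,\infty)$ be smooth, symmetric, concave and homogeneous of degree one, with $f_i:=\partial f/\partial\kappa_i>0$. We consider a closed connected manifold $M^n$ and a smooth family of immersions $X:M^n\times[0,T)\to\R^{n+1}$, $T<\infty$, with
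\[
\partial_tX=-F\nu\ ,\qquad F=F(A)=f(\kappa_1,\dots,\kappa_n)\ .
\]
Here $A=(h_{ij})$ is the second fundamental form, positive on spheres with the outward normal. Its eigenvalues are $\kappa_1\leq\dots\leq\kappa_n$, with principal directions $e_i$ and trace $H$. We write
\[
\cyl_j=(0,\dots,0,1,\dots,1)\qquad(\text{$j$ ones})
\]
for the curvatures of $S^j\times\R^{n-j}$. The following assumptions are in force throughout.

\begin{assumption}[Uniform parabolicity]\label{as:1}
The principal curvatures stay in a symmetric cone $\Gamma_0\subset\Gamma$ whose intersection with the unit sphere is compact.
\end{assumption}

\begin{assumption}\label{as:2}
Either $X(\cdot,0)$ is Alexandrov immersed, or $\cyl_1\notin\Gamma_0$.
\end{assumption}

Assumption \ref{as:1} is automatic if $f$ extends continuously by zero to $\partial\Gamma$, see Remark \ref{rem:pinch}. We fix an integer $1\leq m\leq n$ such that
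\[
\cyl_j\notin\Gamma_0\qquad\text{for }1\leq j<m\ .
\]
The choice $m=1$ is always allowed.

Euler's identity $f=\sum f_i\kappa_i$ shows that $\kappa_n>0$ on $\Gamma$. Averaging over permutations then gives $H>0$ and $F\leq f(\cyl_n)H/n$. Hence $F$, $H$, $\kappa_n$ and $|A|$ are uniformly comparable on $\Gamma_0$. Also $\lambda\leq f_i\leq\lambda^{-1}$ there for some $\lambda>0$.

We denote derivatives of $F$ with respect to $A$ by dots, and set
\[
L=\dot F^{kl}\n_k\n_l\ ,\qquad |A|^2_F=\sum_if_i\kappa_i^2\ ,\qquad\beta=\frac{|\n A|}{F}\ .
\]
Concavity of $f$ implies $\ddot F\leq0$. The evolution equations are (see \cite{Andrews94})
\begin{gather}
(\partial_t-L)F=|A|_F^2F\ ,\qquad\partial_t\nu=\n F\ ,\qquad\partial_td\mu=-FH\,d\mu\ ,\label{eq:evF}\\
(\partial_t-L)h^i_j=\ddot F(\n^iA,\n_jA)+|A|_F^2h^i_j\ .\label{eq:evh}
\end{gather}
We also use the operators
\[
\cL u=Lu+2\dot F(\n\log F,\n u)\ ,\qquad\Delta_Fu=\n_k(\dot F^{kl}\n_lu)\ .
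\]
By \eqref{eq:evF} and the homogeneity of $\dot F$ they satisfy
\begin{equation}\label{eq:ops}
(\partial_t-\cL)\frac uF=\frac1F\left(\partial_t-L-|A|_F^2\right)u\ ,\qquad|\cL u-\Delta_Fu|\leq C\beta|\n u|\ .
\end{equation}
Unless stated otherwise, positive constants $c$ and $C$ depend only on $n$, $f$, $\Gamma_0$ and, in the Alexandrov immersed case, the initial noncollapsing constant $\alpha$ of Proposition \ref{prop:noncollapsed}. In particular they are scale invariant.

Finally, for $E\subset M^n\times[0,T)$ we write $|E|=\iint_Ed\mu\,dt$, and we set
\[
P_r(x_0,t_0)=\{(x,t):|X(x,t)-X(x_0,t_0)|<r,\ t_0-r^2<t\leq t_0\}\ .
\]

\section{Noncollapsing with a gradient term}

In this section $X(\cdot,0)$ is Alexandrov immersed. We carry the two-point computation of \cite{ALM,AL,Brendle} over to this setting, as was done for MCF in \cite{LM}. We give the details because everything later depends on the gradient term.

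Extend $G$ to an immersion of a slightly larger open manifold, with the pulled back flat metric. Since $F>0$, the map $X$ is a local diffeomorphism from spacetime to $\R^{n+1}$. For small $\tau$ it therefore lifts to an embedding $\widetilde X:M^n\times[0,\tau]\to\ov\Omega$, where $G\circ\widetilde X=X$ and $\widetilde X(\cdot,0)$ is the inclusion of the boundary. Let $t_*\leq T$ be the supremum of such $\tau$. For $t<t_*$ the set
\[
\Omega_t=\ov\Omega\setminus\widetilde X(M^n\times[0,t))
\]
is a compact domain with boundary $\widetilde X(M^n\times\{t\})$.

An \emph{inscribed ball} at $(x,t)$ is a subset of $\Omega_t$ which contains $\widetilde X(x,t)$ and is mapped homeomorphically by $G$ onto a closed round ball. Its interior misses $\partial\Omega_t$. The inscribed balls at $(x,t)$ are nested, and by compactness there is a largest one. We denote its radius by $1/\ov Z(x,t)$. Then $\ov Z\geq\kappa_n$. If $\ov Z>\kappa_n$, the largest ball contains $\widetilde X(y,t)$ for some $y\neq x$, since otherwise it could be enlarged. In that case
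\[
\ov Z(x,t)=Z(x,y,t):=\frac{2\ip{X(x,t)-X(y,t)}{\nu(x,t)}}{|X(x,t)-X(y,t)|^2}\ .
\]

\begin{lemma}\label{lem:usc}
The function $\ov Z$ is upper semicontinuous on $M^n\times[0,t_*)$. If the largest inscribed ball at $(x_0,t_0)$ contains $\widetilde X(y_0,t_0)$ with $y_0\neq x_0$, then $Z(x,y,t)\leq\ov Z(x,t)$ for $(x,y,t)$ near $(x_0,y_0,t_0)$.
\end{lemma}

\begin{proof}
Let $(x_i,t_i)\to(x,t)$. The radii of the largest inscribed balls are bounded below, because $\Omega_t$ varies smoothly. A subsequence of these balls converges to an inscribed ball at $(x,t)$, of radius $r$ say. Suppose that along a further subsequence $\ov Z(x_i,t_i)=\kappa_n(x_i,t_i)$, or that the second contact points $y_i$ converge to $x$. Then Taylor's theorem gives $1/r\leq\kappa_n(x,t)\leq\ov Z(x,t)$. Otherwise the limit ball has a second contact point, so it is the largest one. This proves the first claim.

For the second, note that $G$ is injective on a neighbourhood $N$ of the largest ball at $(x_0,t_0)$. Suppose $Z(x,y,t)>\ov Z(x,t)$ at a nearby triple. Then there is an inscribed ball at $(x,t)$ of radius slightly greater than $1/Z(x,y,t)$. It lies in $N$, and its image has $X(y,t)$ as an interior point. Since $\widetilde X(y,t)\in N$, the interior of this ball meets $\partial\Omega_t$, which is impossible.
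\end{proof}

\begin{proposition}\label{prop:viscosity}
Let $0<t_0<t_*$. Suppose that $\phi$ is smooth, and that $\phi\geq\ov Z$ near $(x_0,t_0)$ for $t\leq t_0$, with equality at $(x_0,t_0)$. Then at this point
\[
(\partial_t-L)\phi\leq|A|_F^2\phi-\frac{2\lambda}{n}\frac{|\n\phi|^2}{\phi}\ .
\]
\end{proposition}

\begin{proof}
We use normal coordinates at $x_0$ along the $e_i$, and write $\phi_i=\n_i\phi$. As $H>0$ and $\phi\geq\kappa_n$, we have $\phi-\kappa_i\leq n\phi$.

\emph{Case 1: $\phi>\kappa_n$ at $(x_0,t_0)$.} Let $y_0$ be a second contact point, and put $D=X(x,t)-X(y,t)$ and $d=|D|$. By Lemma \ref{lem:usc} the function
\[
P=\tfrac12\phi(x,t)d^2-\ip{D}{\nu(x,t)}
\]
is nonnegative near $(x_0,y_0,t_0)$ for $t\leq t_0$, and it vanishes at that point. We compute there.

Reflection in $D^\perp$ maps $\nu(x_0)$ to $\nu(y_0)=\nu(x_0)-\phi D$. With $a_i=\ip{D}{e_i}$, we take normal coordinates at $y_0$ along the reflected frame $e_i-2a_iD/d^2$. The condition $\partial_{x^i}P=0$ reads
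\[
\tfrac12d^2\phi_i+(\phi-\kappa_i)a_i=0\ .
\]
Using this, the identity $\ip{D}{\nu(x_0)}=\frac12\phi d^2$ and the Codazzi equations, we find
\begin{align*}
\partial_{x^i}^2P&=\frac{d^2}2\Big(\n_i\n_i\phi-\frac{2\phi_i^2}{\phi-\kappa_i}-\phi^2\kappa_i+\phi\kappa_i^2\Big)+\phi-\kappa_i-\ip{D}{\n h_{ii}}\ ,\\
\partial_{x^i}\partial_{y^i}P&=-(\phi-\kappa_i)\ ,\qquad\qquad\partial_{y^i}^2P=\phi-h_{ii}(y_0)\ ,\\
\partial_tP&=\frac{d^2}2\left(\partial_t\phi-\phi^2F(x_0)\right)+F(x_0)-F(y_0)-\ip{D}{\n F}\ .
\end{align*}
With $f_i$ evaluated at $x_0$, it follows that
\begin{align*}
0&\geq\partial_tP-\sum_if_i(\partial_{x^i}+\partial_{y^i})^2P\\
&=\frac{d^2}2\Big((\partial_t-L)\phi-|A|_F^2\phi+2\sum_i\frac{f_i\phi_i^2}{\phi-\kappa_i}\Big)+\sum_if_ih_{ii}(y_0)-F(y_0)\ .
\end{align*}
Concavity and homogeneity give $F(y_0)\leq\sum f_ih_{ii}(y_0)$, and the claim follows.

\emph{Case 2: $\phi=\kappa_n$ at $(x_0,t_0)$.} The endomorphism $S=\phi\operatorname{Id}-A$ is nonnegative nearby for $t\leq t_0$. Let $e$ be a unit vector in its kernel at $(x_0,t_0)$. Then $(\n S)(e,e)=0$. Along the geodesic $\gamma$ of $M_{t_0}$ with $\gamma'(0)=e$ we have
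\[
Z(x_0,\gamma(s),t_0)=\kappa_n+\tfrac s3(\n_eA)(e,e)+O(s^2)\ .
\]
The left side is at most $\ov Z(x_0,t_0)=\kappa_n$ for small $s$ of either sign. Hence $\n_e\phi=(\n_eA)(e,e)=0$. Thus $\phi_p=0$ whenever $\kappa_p=\kappa_n$.

If $\kappa_p<\kappa_n$, the Codazzi equations give $\n_nS_{np}=-\n_ph_{nn}=-\phi_p$. Extend $e_n$ to a vector field $V$ such that, at the point,
\[
\n_nV=\sum_{\kappa_p<\kappa_n}\frac{\phi_p}{\phi-\kappa_p}e_p\ ,\qquad\n_kV=0\quad(k<n)\ .
\]
The function $\ip{SV}{V}$ has a minimum there, so
\[
0\geq(\partial_t-L)\ip{SV}{V}=(\partial_t-L)(\phi-h^n_n)+2f_n\sum_{\kappa_p<\kappa_n}\frac{\phi_p^2}{\phi-\kappa_p}\ .
\]
By \eqref{eq:evh} we have $(\partial_t-L)h^n_n\leq|A|_F^2\phi$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:noncollapsed}
Let $\alpha>0$ be such that $\ov Z\leq F/\alpha$ at $t=0$. Then $t_*=T$, and $\ov Z\leq F/\alpha$ on $M^n\times[0,T)$.
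\end{proposition}

\begin{proof}
Let $\tau<t_*$ and $\e>0$. Suppose that $\ov Z/F-\e t$ attains its maximum $a$ over $M^n\times[0,\tau]$ at a positive time. Then Proposition \ref{prop:viscosity} applies to $\phi=(a+\e t)F$ and gives $\e F\leq0$, which is false. So the estimate holds for $t<t_*$.

Suppose that $t_*<T$. The speed is bounded up to time $t_*$, so $\widetilde X$ extends smoothly to that time, and the last slice lies in the interior of $\ov\Omega$. An injective local diffeomorphism on a compact set is injective on a neighbourhood of it. By the definition of $t_*$ we must therefore have $\widetilde X(x,t_*)=\widetilde X(y,s)$ for some $(y,s)\neq(x,t_*)$. As $\widetilde X$ is open and injective on $M^n\times(0,t_*)$, necessarily $s=t_*$.

The parts of small neighbourhoods of $(x,t_*)$ and $(y,t_*)$ with $t<t_*$ have disjoint images. This forces $\nu(y,t_*)=-\nu(x,t_*)$, and so
\[
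X(x,t)-X(y,t)=(t_*-t)\big(F(x,t_*)+F(y,t_*)\big)\nu(x,t)+O((t_*-t)^2)\ .
\]
The radius of the largest inscribed ball at $(x,t)$ is bounded below. For $t$ close to $t_*$ the point $\widetilde X(y,t)$ thus lies in the interior of this ball, a contradiction.
\end{proof}

\section{A monotonicity formula}

Let $w$ be the smooth solution on $M^n\times[0,T)$ of the linear problem
\begin{equation}\label{eq:w}
(\partial_t-\cL)w=\beta^2\ ,\qquad w(\cdot,0)=0\ .
\end{equation}
This function is invariant under parabolic rescaling of the flow.

\begin{theorem}\label{thm:w}
We have $0\leq w\leq C$ on $M^n\times[0,T)$.
\end{theorem}

\begin{proof}
The lower bound is the maximum principle. For the upper bound, decompose
\[
\n_kA=\n_k^\perp A+s_kA\ ,\qquad\ip{\n_k^\perp A}{A}=0\ .
\]
The function $Q=|A|+H$ is homogeneous of degree one. It satisfies $\dot Q\geq0$ and $\ddot Q(\n_kA,\n_kA)=|\n_k^\perp A|^2/|A|$. By \eqref{eq:evh},
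\[
(\partial_t-L-|A|_F^2)Q=\dot Q^{ij}\ddot F(\n_iA,\n_jA)-\dot F^{kl}\ddot Q(\n_kA,\n_lA)\ .
\]
The first term on the right is nonpositive. So $q=Q/F$, which lies between $0$ and $C$, satisfies
\begin{equation}\label{eq:q}
(\partial_t-\cL)q\leq-c\frac{|\n^\perp A|^2}{F^2}\ .
\end{equation}

Suppose first that $\cyl_1\notin\Gamma_0$, so that $A$ has rank at least two. We use the Codazzi equations as in \cite{Huisken84}. A tensor $s_kh_{ij}$ with $s\neq0$ is totally symmetric only if $A$ is a multiple of $s\otimes s$. By compactness we therefore have $|\n^\perp A|^2\geq c|\n A|^2$. Thus $(\partial_t-\cL)(q+c_0w)\leq0$ for some $c_0>0$, and the maximum principle bounds $w$.

Now suppose that the flow is Alexandrov immersed. Since $\n_kF=\dot F(\n_k^\perp A)+s_kF$, we have
\begin{equation}\label{eq:split}
|\n A|^2\leq C\left(|\n^\perp A|^2+|\n F|^2\right)\ .
\end{equation}
Let $\phi$ touch $\ov Z$ as in Proposition \ref{prop:viscosity}, and put $z=\phi/F$. At the point of contact $z\geq\kappa_n/F\geq c$. By \eqref{eq:ops} and the identity $\n\log F=\n\log\phi-\n\log z$,
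\[
(\partial_t-\cL)z^2\leq-\frac{4\lambda}nz^2|\n\log\phi|^2-2\lambda z^2|\n\log z|^2\leq-c|\n\log F|^2\ .
\]
Adding \eqref{eq:q} and using \eqref{eq:split}, we obtain $c_0>0$ such that, at any such point,
\begin{equation}\label{eq:qz}
(\partial_t-\cL)(q+z^2+c_0w)\leq0\ .
\end{equation}

Suppose that $q+(\ov Z/F)^2+c_0w-\e t$ attains its maximum $a$ over $M^n\times[0,\tau]$ at a positive time. Then $\phi=F\sqrt{a+\e t-q-c_0w}$ is smooth and touches $\ov Z$ from above, and \eqref{eq:qz} gives $\e\leq0$. So for $\e>0$ the maximum is attained at $t=0$. Letting $\e\to0$ yields $c_0w\leq C+\alpha^{-2}$.
\end{proof}

The next lemma shows how $w$ absorbs error terms.

\begin{lemma}\label{lem:absorb}
Let $\ell:\R\to\R$ be smooth with $|\ell'|+|\ell''|\leq n+2$, and let $U=\ell(\log F)-Kw$. Then
\[
(\partial_t-\Delta_F)e^U\leq e^U\Big(\ell'(\log F)|A|_F^2-(K-C)\beta^2-\frac\lambda2|\n U|^2\Big)\ ,
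\]
where $C$ does not depend on $\ell$ or $K$.
\end{lemma}

\begin{proof}
By \eqref{eq:evF} and \eqref{eq:w},
\[
(\partial_t-\cL)U=\ell'|A|_F^2-(\ell'+\ell'')\dot F(\n\log F,\n\log F)-K\beta^2\leq\ell'|A|_F^2-(K-C)\beta^2\ .
\]
By \eqref{eq:ops},
\[
e^{-U}(\partial_t-\Delta_F)e^U\leq(\partial_t-\cL)U+C\beta|\n U|-\lambda|\n U|^2\ .
\]
Young's inequality finishes the proof.
\end{proof}

Differentiating $\int F^md\mu$ produces the reaction term $R=m|A|_F^2-FH$. This has no sign, but we can trade it for gradient terms. Integrating Simons' identity for this purpose goes back to \cite{Huisken84}, and the tensor $\cC$ below is used in \cite{BH,LL}. Here we need an inequality which remains valid at the cylinder $\cyl_m$, with no loss in the exponent.

\begin{lemma}\label{lem:simons}
For every smooth $v\geq0$ on $M_t$,
\[
\int_{M_t}vR\,d\mu\leq C\int_{M_t}\left(\beta^2v+\beta|\n v|\right)d\mu\ .
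\]
\end{lemma}

\begin{proof}
Simons' identity states that
\[
\n_{(i}\n_{j)}h_{kl}-\n_{(k}\n_{l)}h_{ij}=\cC_{ijkl}\ ,\qquad\cC=A\otimes A^2-A^2\otimes A\ .
\]
We have
\[
|\cC|^2=\sum_{i,j}\kappa_i^2\kappa_j^2(\kappa_i-\kappa_j)^2\ ,\qquad
Y:=\frac{\ip{\cC}{g\otimes A}}{|A|^2}=\frac{1}{|A|^2}\sum_{i<j}\kappa_i\kappa_j(\kappa_i-\kappa_j)^2\ .
\]
We claim that there are constants $a\in\R$ and $N>0$ such that
\begin{equation}\label{eq:algebra}
R-aY\leq N\frac{|\cC|^2}{|A|^4}\qquad\text{on }\Gamma_0\ .
\end{equation}
Both sides are homogeneous of degree two. By compactness it suffices to check this near the zeros of $\cC$. Up to scaling and permutation, these are the points $\cyl_j\in\Gamma_0$, and they have $j\geq m$. At $\cyl_j$ we have $|A|_F^2=F$ and $H=j$, so $R=(m-j)F$ and $Y=0$. For $j>m$ the left side of \eqref{eq:algebra} is thus negative near $\cyl_j$, whatever $a$ is.

Suppose $\cyl_m\in\Gamma_0$, and write nearby points as $(\xi_1,\dots,\xi_{n-m},1+\eta_1,\dots,1+\eta_m)$. By scaling we may assume $\sum\eta_j=0$. Symmetry gives $R=a\sum\xi_i+O(|\xi|^2+|\eta|^2)$ for some $a$, which we now fix. Direct expansion gives
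\[
Y=\sum\xi_i+O(|\xi|^2+|\eta|^2)\ ,\qquad|\cC|^2\geq c(|\xi|^2+|\eta|^2)\ .
\]
This proves \eqref{eq:algebra}.

Hence $R\leq\ip{B}{\cC}$, where $B=a|A|^{-2}g\otimes A+N|A|^{-4}\cC$ satisfies $|B|\leq C/F$ and $|\n B|\leq C\beta/F$. Multiply by $v$, insert Simons' identity and integrate by parts once.
\end{proof}

\begin{theorem}\label{thm:mono}
There is a constant $K$ such that
\[
\frac d{dt}\int_{M_t}F^me^{-Kw}d\mu\leq-\int_{M_t}F^{m-2}|\n A|^2e^{-Kw}d\mu\ .
\]
Writing $I_0=\int_{M_0}F^md\mu$, we have
\begin{equation}\label{eq:critical}
\sup_{t<T}\int_{M_t}|A|^md\mu+\int_0^T\!\!\int_{M_t}|A|^{m-2}|\n A|^2d\mu\,dt\leq CI_0
\end{equation}
and, for every $\Lambda>0$,
\begin{equation}\label{eq:weak}
|\{F\geq\Lambda\}|\leq CI_0\Lambda^{-m-2}\ .
\end{equation}
\end{theorem}

\begin{proof}
Let $U$ be as in Lemma \ref{lem:absorb}. Integrating that lemma gives
\[
\frac d{dt}\int e^Ud\mu\leq\int e^U\Big(R+(\ell'-m)|A|_F^2-(K-C)\beta^2-\frac\lambda2|\n U|^2\Big)d\mu\ .
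\]
By Lemma \ref{lem:simons} with $v=e^U$,
\[
\int e^UR\,d\mu\leq\int e^U\Big(C\beta^2+\frac\lambda2|\n U|^2\Big)d\mu\ .
\]
So for $K$ large, independently of $\ell$,
\begin{equation}\label{eq:general}
\frac d{dt}\int e^Ud\mu\leq\int e^U\left((\ell'-m)|A|_F^2-\beta^2\right)d\mu\ .
\end{equation}
The choice $\ell(s)=ms$ gives the monotonicity formula. Estimate \eqref{eq:critical} follows from it by Theorem \ref{thm:w}.

Next take $\ell(s)=ms-\tanh(s-\log\Lambda)$. Then $e^U$ is again comparable to $F^m$. Moreover $m-\ell'=\cosh^{-2}(\log(F/\Lambda))$ is positive, and is at least $\Lambda^2/F^2$ where $F\geq\Lambda$. Integrating \eqref{eq:general} in time gives
\[
\Lambda^2\iint_{\{F\geq\Lambda\}}F^md\mu\,dt\leq CI_0\ ,
\]
which implies \eqref{eq:weak}.
\end{proof}

\begin{remark}\label{rem:pinch}
The inequality $(\partial_t-\cL)q\leq0$ does not require Assumption \ref{as:1}, and it gives $|A|\leq F\max_{M_0}q$. Hence Assumption \ref{as:1} holds whenever $f$ extends continuously by zero to $\partial\Gamma$. This covers $H$ on the half-space $\{H>0\}$. It covers $\sigma_k^{1/k}$ and $\sigma_k/\sigma_{k-1}$ on the cone $\{\sigma_1,\dots,\sigma_k>0\}$, with $m=k$. It also covers the speed $\big(\sum_{i<j}(\kappa_i+\kappa_j)^{-1}\big)^{-1}$ of \cite{BH} on the two-convex cone, with $m=n-1$.
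\end{remark}

\section{An $\e$-regularity theorem}

Subsolutions for the divergence form operator $\Delta_F$ satisfy a mean value inequality with no dependence on the size of the curvature. For MCF such an inequality follows from Huisken's formula, see \cite{Ecker}. We use Moser iteration instead.

\begin{lemma}\label{lem:meanvalue}
Let $t_0\geq r^2$, and let $u\geq0$ be Lipschitz with $(\partial_t-\Delta_F)u\leq0$ weakly on $P_r(x_0,t_0)$. Then
\[
u(x_0,t_0)^2\leq Cr^{-n-2}\iint_{P_r(x_0,t_0)}u^2d\mu\,dt\ .
\]
\end{lemma}

\begin{proof}
Let $0\leq\zeta\leq1$ be a cutoff function on $\R^{n+1}\times\R$ which vanishes near the parabolic boundary of $P_r$. Let $p\geq2$ and $v=u^{p/2}$. Testing with $pu^{p-1}\zeta^2$ gives
\[
\frac d{dt}\int v^2\zeta^2d\mu+\int\left(c|\n(v\zeta)|^2+FHv^2\zeta^2\right)d\mu\leq C\int v^2\left(|D\zeta|^2+|\partial_t\zeta|+F\zeta|D\zeta|\right)d\mu\ .
\]
Since $F$ and $H$ are comparable, Young's inequality allows us to absorb the last term. Thus
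\begin{equation}\label{eq:cacc}
\sup_t\int v^2\zeta^2d\mu+\iint\left(|\n(v\zeta)|^2+H^2v^2\zeta^2\right)d\mu\,dt\leq C\iint v^2\left(|D\zeta|^2+|\partial_t\zeta|\right)d\mu\,dt\ ,
\end{equation}
with $C$ independent of $p$.

The Michael--Simon inequality \cite{MS} states that $\|\psi\|_{L^{n/(n-1)}}\leq C_n\int(|\n\psi|+|H\psi|)d\mu$. We apply it to $\psi^2$ if $n=2$, and to $|\psi|^{2(n-1)/(n-2)}$ if $n\geq3$. With H\"older's inequality this gives
\[
\int|\psi|^{2+4/n}d\mu\leq C\int\left(|\n\psi|^2+H^2\psi^2\right)d\mu\ \Big(\int\psi^2d\mu\Big)^{2/n}\ .
\]
Rescale so that $r=1$, and put $r_j=\frac12+2^{-j-1}$ and $p_j=2(1+\frac2n)^j$. Taking $\psi=v\zeta$ and using \eqref{eq:cacc}, we obtain
\[
\|u\|_{L^{p_{j+1}}(P_{r_{j+1}})}\leq(C4^j)^{1/p_j}\|u\|_{L^{p_j}(P_{r_j})}\ .
\]
The product of these factors over $j\geq0$ converges, which proves the lemma.
\end{proof}

\begin{theorem}\label{thm:epsreg}
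There is a constant $\delta>0$ such that, if $t_0\geq r^2$ and $F(x_0,t_0)\geq1/r$, then
\[
\left|P_r(x_0,t_0)\cap\{F\geq\delta/r\}\right|\geq\delta r^{n+2}\ .
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:absorb} with $\ell(s)=-\log(1+r^{-2}e^{-2s})$. Then
\[
\ell'(\log F)|A|_F^2=\frac{2|A|_F^2}{1+r^2F^2}\leq\frac{C_1}{r^2}\ .
\]
So there is a constant $K_0$ such that, for every $K\geq K_0$, the function
\begin{equation}\label{eq:uK}
u_K=\frac{r^2F^2}{1+r^2F^2}\exp\Big(-Kw-C_1\frac{t-t_0+r^2}{r^2}\Big)
\end{equation}
satisfies $(\partial_t-\Delta_F)u_K\leq0$. On $P_r(x_0,t_0)$ we have $u_{K_0}\leq\min\{1,r^2F^2\}$. By Theorem \ref{thm:w} there is a constant $\theta>0$ with $u_{K_0}(x_0,t_0)\geq2\theta$. Lemma \ref{lem:meanvalue}, applied to $(u_{K_0}-\theta)_+$, now gives
\[
\theta^2\leq Cr^{-n-2}\big|P_r(x_0,t_0)\cap\{r^2F^2\geq\theta\}\big|\ .\qedhere
\]
\end{proof}

\section{Applications}

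The \emph{singular set} $\mathcal S\subset\R^{n+1}$ consists of all limits of sequences $X(x_i,t_i)$ along which $|A|(x_i,t_i)\to\infty$. Every point outside $\mathcal S$ has a neighbourhood in which the curvature stays bounded up to time $T$.

\begin{theorem}[Size of the singular set]\label{thm:singular}
Under Assumptions \ref{as:1} and \ref{as:2}, for every $0<r<\sqrt T$ the set $\mathcal S$ can be covered by at most $CI_0r^{m-n}$ balls of radius $4r$. In particular the $r$-neighbourhood of $\mathcal S$ has volume at most $CI_0r^{m+1}$, and
\[
\mathcal H^{n-m}(\mathcal S)\leq C\int_{M_0}F^md\mu\ .
\]
\end{theorem}

\begin{proof}
Let $y_1,\dots,y_N\in\mathcal S$ have mutual distances at least $4r$. Choose $(x_i,t_i)$ with $t_i\geq r^2$, $|X(x_i,t_i)-y_i|<r$ and $F(x_i,t_i)\geq1/r$. The sets $P_r(x_i,t_i)$ are disjoint. By Theorem \ref{thm:epsreg} and \eqref{eq:weak},
\[
N\delta r^{n+2}\leq|\{F\geq\delta/r\}|\leq CI_0r^{m+2}\ .
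\]
A maximal such family gives the covering.
\end{proof}

\begin{theorem}[Bounded diameter]\label{thm:diam}
Under Assumption \ref{as:1}, suppose either that $n=2$ and $X(\cdot,0)$ is Alexandrov immersed, or that $n\geq3$ and $\kappa_1+\kappa_2>0$ on $\Gamma_0$. Then the intrinsic diameter satisfies
\[
\sup_{t<T}\operatorname{diam}(M_t)\leq C\int_{M_0}F^{n-1}d\mu\ .
\]
\end{theorem}

\begin{proof}
In both cases Assumption \ref{as:2} holds and we may take $m=n-1$. By Topping's theorem \cite{Topping}, every closed connected immersed $n$-manifold in Euclidean space has intrinsic diameter at most $C_n\int|H|^{n-1}d\mu$. Now apply \eqref{eq:critical}.
\end{proof}

\begin{remark}
The exponent $m$ is critical. On the shrinking cylinder $S^m\times\R^{n-m}$, the integral of $|A|^p$ per unit volume of the axis is constant for $p=m$ and blows up for $p>m$. The dimension in Theorem \ref{thm:singular} is attained, for example, by a thin torus of revolution which MCF contracts to a circle.
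\end{remark}

For MCF, Huisken's formula produces a self-similar model at each singular point. The bound on $w$ gives a local substitute for this too.

\begin{theorem}[Cylindrical blow-ups]\label{thm:cyl}
Under Assumption \ref{as:1}, let $X(\cdot,0)$ be Alexandrov immersed and let $y\in\mathcal S$. Then there are points $(x_i,t_i)$ with $X(x_i,t_i)\to y$ and $F(x_i,t_i)\to\infty$ which have the following property. After rescaling by $F(x_i,t_i)$, the flow converges smoothly, on an intrinsic backward parabolic neighbourhood of $(x_i,t_i)$ of fixed size, to a piece of a shrinking $S^j\times\R^{n-j}$ with $m\leq j\leq n$.
\end{theorem}

\begin{proof}
In this proof constants may also depend on $G$.

\emph{Step 1: area bounds.} For a cutoff function $\zeta\geq0$ on $\R^{n+1}$, the inequality $H>0$ gives $\frac d{dt}\int\zeta\,d\mu\leq\int F|D\zeta|\,d\mu$. By Proposition \ref{prop:noncollapsed} the lift $\widetilde X$ is an embedding, and it pulls back the volume of $\ov\Omega$ to $F\,d\mu\,dt$. Therefore
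\[
\int_{M_t}\zeta\,d\mu\leq\int_{M_0}\zeta\,d\mu+\int_{\ov\Omega}|D\zeta|\circ G\ .
\]
As $G$ has bounded multiplicity, the area of $M_t$ in any ball of radius $r$ is at most $Cr^n$. Applying \eqref{eq:cacc} with $u=1$ on $P_{4r}$, we also get, for $t_0\geq16r^2$,
\begin{equation}\label{eq:F2}
\iint_{P_{3r}(x_0,t_0)}F^2d\mu\,dt\leq Cr^n\ .
\end{equation}

\emph{Step 2: many points almost minimise $w$.} Let $w_*$ be the lower limit of $w$ as $X\to y$ and $F\to\infty$. Fix $\e>0$, and choose $\Lambda_0>1/\e$ such that $w\geq w_*-\e$ wherever $F\geq\Lambda_0$ and $|X-y|\leq1/\Lambda_0$. Choose $(x_0,t_0)$ with $w(x_0,t_0)\leq w_*+\e$, such that $r=1/F(x_0,t_0)$ and $|X(x_0,t_0)-y|$ are much smaller than $1/\Lambda_0$ and $\sqrt T$. Write $P_r=P_r(x_0,t_0)$ and set
\[
u=u_{K_0}\exp\left(-(w-w_*+\e)/\e\right)\ .
\]
This is a constant multiple of the function $u_{K_0+1/\e}$ in \eqref{eq:uK}, so it is a subsolution. We have $u(x_0,t_0)\geq2\theta e^{-2}$, and $u\leq\min\{1,r^2F^2\}$ on $P_r\cap\{F\geq\Lambda_0\}$.

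Since $r\Lambda_0$ is small, $(u-\theta e^{-2})_+$ vanishes near $\{F=\Lambda_0\}$. It therefore remains a subsolution when we set it to zero on $\{F<\Lambda_0\}$. Lemma \ref{lem:meanvalue} gives a set $E\subset P_r$ with $|E|\geq cr^{n+2}$ on which
\[
F\geq c/r\ ,\qquad w\leq w_*+C\e\ .
\]
These constants do not depend on $\e$.

\emph{Step 3: one of these points has controlled curvature nearby.} Let $\Lambda>1$ and $\rho=r/\Lambda$. Take a maximal family of points $p_k\in P_{2r}\cap\{F\geq1/\rho\}$ for which the sets $P_\rho(p_k)$ are disjoint. By Theorem \ref{thm:epsreg} and \eqref{eq:F2}, it has at most $C\Lambda^n$ members.

Suppose that $p\in P_r$ and that $P_\rho(p)$ meets $\{F\geq1/\rho\}$. Then $p$ lies within $3\rho$ in space and $2\rho^2$ in time of some $p_k$. By the area bound, the set of such $p$ has measure at most
\[
C\Lambda^n\rho^{n+2}=C\Lambda^{-2}r^{n+2}\ .
\]
Fix $\Lambda$, independently of $\e$, so that this is less than $|E|$. We obtain $p_\e\in E$ with $F\leq\Lambda/r$ on $P_{r/\Lambda}(p_\e)$.

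\emph{Step 4: passing to the limit.} Rescale by $1/r$ about $p_\e$. Near $p_\e$ the flow is a graph of definite size with bounded curvature, and it solves a concave, uniformly parabolic equation. The Evans--Krylov estimates \cite{Krylov} give a uniform H\"older bound for $A$. Hence $F\geq c/2$ on a smaller backward neighbourhood of definite size. There Schauder estimates bound all derivatives of $A$, and by \eqref{eq:w} and Theorem \ref{thm:w} also those of $w$.

As $\e\to0$, a subsequence converges smoothly. The limit of $w$ is at least $w_*$, equals $w_*$ at the base point, and satisfies $(\partial_t-\cL)w=\beta^2\geq0$. By the strong maximum principle it is constant, so $\n A=0$ on the limit. A non-flat hypersurface with parallel second fundamental form is a piece of a round $S^j\times\R^{n-j}$ with $j\geq1$, see \cite{Lawson}. Its curvatures lie in $\Gamma_0$, so $j\geq m$. Finally $c\leq rF(p_\e)\leq\Lambda$, so we may equally rescale by $F(p_\e)$.
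\end{proof}

\begin{remark}
Without Assumption \ref{as:2} the method breaks down, already for MCF. Consider the product of a line with a non-circular shrinking Abresch--Langer curve. This flow is mean convex and has $|A|=H$, but by scaling the spacetime integral of $|\n A|^2/H$ per unit length diverges. We do not know whether the diameter stays bounded for every closed immersed mean convex surface moving by MCF.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Andrews94} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. Partial Differential Equations 2 (1994).

\bibitem{AndrewsNC} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem{AL} B. Andrews and M. Langford, \emph{Two-sided non-collapsing curvature flows}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016).

\bibitem{ALM} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

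\bibitem{Brendle} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).

\bibitem{BH} S. Brendle and G. Huisken, \emph{A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds}, Invent. Math. 210 (2017).

\bibitem{BrendleHung} S. Brendle and P.-K. Hung, \emph{A sharp inscribed radius estimate for fully nonlinear flows}, Amer. J. Math. 141 (2019).

\bibitem{CHN} J. Cheeger, R. Haslhofer and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. 23 (2013).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016).

\bibitem{Ecker} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{GH} P. Gianniotis and R. Haslhofer, \emph{Diameter and curvature control under mean curvature flow}, Amer. J. Math. 142 (2020).

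\bibitem{Head} J. Head, \emph{On the mean curvature evolution of two-convex hypersurfaces}, J. Differential Geom. 94 (2013).

\bibitem{HJ} Y. Huang and W. Jiang, \emph{The bounded diameter conjecture and sharp geometric estimates for mean curvature flow}, arXiv:2510.17060.

\bibitem{Huisken84} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984).

\bibitem{Huisken90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem{Krylov} N. V. Krylov, \emph{Nonlinear elliptic and parabolic equations of the second order}, Reidel, 1987.

\bibitem{LM} B. Lambert and E. M\"ader-Baumdicker, \emph{A note on Alexandrov immersed mean curvature flow}, arXiv preprint, 2022.

\bibitem{LL} M. Langford and S. Lynch, \emph{Sharp one-sided curvature estimates for fully nonlinear curvature flows and applications to ancient solutions}, J. Reine Angew. Math. 765 (2020).

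\bibitem{Lawson} H. B. Lawson, \emph{Local rigidity theorems for minimal hypersurfaces}, Ann. of Math. 89 (1969).

\bibitem{Lynch} S. Lynch, \emph{Convexity estimates for hypersurfaces moving by concave curvature functions}, Duke Math. J. 171 (2022).

\bibitem{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem{Topping} P. Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. 83 (2008).

\bibitem{White} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\end{thebibliography}

\end{document}
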